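\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\dlog}{dlog}
\def\C{\mathbb C}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\F{\mathbb F}\def\EE{\mathbb E}\def\OO{\mathcal O}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cG{\mathcal G}\def\cN{\mathcal N}\def\cV{\mathcal V}
\def\pp{\mathfrak p}\def\PP{\mathfrak P}\def\fa{\mathfrak a}
\def\sT{\mathsf T}\def\sV{\mathsf V}\def\ve{\varepsilon}
\def\INTE{K_2^T(E)_{\textup{int}}}

\begin{document}

\title[$\ell$-adic regulators over non-Abelian fields]{$\ell$-adic regulators and Selmer groups of elliptic curves over non-Abelian cubic and quartic fields}
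\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brunault, de Jeu, Liu and Rodriguez Villegas constructed families of elliptic curves over cubic and quartic fields $F$ with $[F:\Q]$ integral elements in $K_2$. Fix an odd prime $\ell$. We prove that the $\ell$-adic regulator of these elements is non-zero for all but finitely many members whose parameter has good reduction at $\ell$. For these curves we prove the analogue of Leopoldt's conjecture and, in the ordinary case, Mazur's conjecture on one branch of the cyclotomic tower. The elements form a basis of the Bloch--Kato Selmer group, and the rank predicted by Beilinson is correct after $\ell$-adic completion.
\end{abstract}

\maketitle

\section{Introduction}

Dirichlet's unit theorem has an $\ell$-adic companion, Leopoldt's conjecture, and the conjectures of Beilinson~\cite{Be} have several. Bloch and Kato~\cite{BK} predict that the integral $K$-groups of a variety over a number field span certain Selmer groups. Jannsen~\cite{Ja} extended Leopoldt's conjecture to the cohomology of varieties, and Perrin-Riou~\cite{PR} conjectured formulae for $\ell$-adic $L$-values in terms of $\ell$-adic regulators. For elliptic curves these statements are tied to Mazur's conjecture~\cite{Ma} that the Selmer group over the cyclotomic tower is cotorsion.

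The main results for elliptic curves rest on Euler systems: elliptic units in the case of complex multiplication \cite{BK,Ki}, and Beilinson's elements for curves over $\Q$ and Abelian base fields~\cite{Ka04}. Even there, the conclusions for $K_2$ at a given prime need a hypothesis such as the non-vanishing of an $\ell$-adic $L$-value. Asakura~\cite{As} proved a surjectivity theorem for Tate curves over local fields. Numerical evidence over $\Q$ can be found in \cite{AC,Ro}.

This article concerns the elliptic curves $E$ constructed by Brunault, de Jeu, Liu and Rodriguez Villegas~\cite{BJLR}. They are defined over cubic and quartic fields $F$, in general non-Abelian, where those Euler systems are not available. Each carries $[F:\Q]$ explicit elements of $\INTE$, the integral part of the kernel of the tame symbol, and it is shown in~\cite{BJLR} that their real regulator is non-zero for large values of the parameter. We prove the $\ell$-adic counterpart of this result together with a matching upper bound for the Selmer group. For one of the families the outcome is as follows; the notation is explained in Section~\ref{conj}.

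\begin{theorem}\label{sample}
Let $t$ be a root of $X^3+aX^2-(a+1)X+1$ with $a\in\Z$, let $F=\Q(t)$, and let
\[
E:\ y^2+(1+t-t^2)xy-(t^3-t^2)y=x^3-(t^3-t^2)x^2 .
\]
Fix an odd prime $\ell$. The following hold for all but finitely many $a$ such that $\ell$ does not divide $((a^2+a-3)^2-32)(a^3+8a^2-44a-344)$.
\begin{enumerate}
\item The elements $S_1,S_2,S_3$ of \cite{BJLR} form a basis of the Bloch--Kato Selmer group of $H^1(\bar E,\Q_\ell(2))$.
\item Leopoldt's conjecture holds for $E$, that is, $H^2(G_S,H^1(\bar E,\Q_\ell))=0$.
\item If $E$ is ordinary above $\ell$, then the $\ell$-adic regulator of $S_1,S_2,S_3$ is non-zero, and the $\omega^{-1}$-part of $\Sel_{\ell^\infty}(E/F(\mu_{\ell^\infty}))$ is cotorsion.
\end{enumerate}
\end{theorem}

The two factors in the condition are the discriminant of the cubic and, up to sign, the norm of the discriminant of $E$. For $\ell=3$, part~(3) gives Mazur's conjecture for the twist of $E$ by $-3$ over the cyclotomic $\Z_3$-extension of $F$, and the reduction is good and ordinary whenever $a\not\equiv1\bmod 3$. The statement for all the families of \cite{BJLR} is Theorem~\ref{main}.

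To show that the regulator is non-zero, we view it as an $\ell$-adic analytic function of $a$. Its entries satisfy the same differential equations as those of the real regulator, so we can transport it to $\C$ and continue it to the cusps. This passage from $\ell$-adic to complex power series is borrowed from Lawrence and Venkatesh~\cite{LV}.

For the upper bound we use symbols whose tame symbols factor into small primes, as in the number field sieve. They give far more equations than unknowns. We solve the equations by an $L^2$ argument in the spirit of Garland~\cite{Ga}, and find that certain classes in $SK_1$ of a curve are torsion, as a conjecture of Bloch~\cite{Bl} predicts. These classes then kill the dual Selmer group by reciprocity, as in Kolyvagin's method~\cite{Ko}.

These results fall short of Beilinson's conjecture itself. We do not exclude infinitely $\ell$-divisible elements, so we obtain the exact rank of $\INTE$ only if this group is finitely generated, and we prove nothing about $L^*(E,0)$. The finite set of exceptions depends on $\ell$.

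Section~\ref{conj} recalls the $\ell$-adic conjectures. Section~\ref{recip} contains the reciprocity criterion, and does not involve the families. In Section~\ref{families} we prove the non-vanishing of the regulator and deduce the main theorem from the upper bound. The longer proof of the upper bound is given in Section~\ref{vanishing}, except for a counting estimate which is proved in Section~\ref{counting}.

\section{The $\ell$-adic conjectures}\label{conj}

Let $E$ be an elliptic curve over a number field $F$ of degree $d$. Put $T=T_\ell E$ and $V=T\otimes\Q$, so that $H^1(\bar E,\Q_\ell(n))=V(n-1)$. Let $S$ consist of the infinite places, the places above $\ell$ and the bad places, and let $G_S$ be the Galois group of the maximal extension of $F$ unramified outside $S$. The groups $\INTE\subset K_2^T(E)\subset K_2(F(E))$ are the kernels of the tame symbols on a regular proper model and on $E$ respectively.

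By Suslin \cite[Corollary~23.4]{Su}, the Chern class embeds $K_2^T(E)/N$ in $H^2(E,\mu_N^{\otimes2})$. The origin of $E$ splits the latter group as
\begin{equation}\label{split}
H^2(F,\mu_N^{\otimes2})\oplus H^1(F,E[N](1))\oplus H^0(F,\mu_N).
\end{equation}
The middle component defines $\reg_\ell\colon K_2^T(E)\to H^1(F,T(1))$. Bloch and Kato \cite[Conjecture~5.3]{BK} predict that $\INTE$ spans their Selmer group $H^1_f(F,V(1))$, which should have dimension $d$. The local conditions defining $H^1_f$ for $V(1)$ and for $V(-1)$ are each other's annihilators, and global duality gives
\begin{equation}\label{euler}
\dim H^1_f(F,V(1))-\dim H^1_f(F,V(-1))=2d-d=d .
\end{equation}
Here $2d$ comes from the places above $\ell$ and $-d$ from the infinite places.

Leopoldt's conjecture says that $H^2(G_S,\Q_\ell)=0$. Its analogue for $E$ is the case $i=1$, $n=0$ of \cite[Conjecture~1]{Ja}, namely $H^2(G_S,V(-1))=0$.

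Suppose that $E$ has good reduction at all $v\mid\ell$. Then $H^1(F_v,V(1))=H^1_f(F_v,V(1))$, and the Bloch--Kato logarithm identifies this space with $H^1_{\rm dR}(E/F_v)$. Thus an element $\alpha\in K_2^T(E)$ and an embedding $\sigma\colon F\to\bar\Q_\ell$ give a class $\nu_\sigma(\alpha)\in H^1_{\rm dR}(E^\sigma)$. Given non-zero linear forms $l_\sigma$ on these planes, the \emph{$\ell$-adic regulator} of $\alpha_1,\dots,\alpha_d$ is
\[
R_\ell=\det\bigl(l_\sigma(\nu_\sigma(\alpha_j))\bigr)_{\sigma,j}.
\]
When the reduction is ordinary we always take $l_\sigma$ to vanish on the unit root line.

Finally, let $\ell$ be odd and unramified in $F$. Put $F_\infty=F(\mu_{\ell^\infty})$, and let $\omega$ be the Teichm\"uller character of $\Gal(F(\mu_\ell)/F)$. If $E$ is ordinary above $\ell$, Mazur's conjecture asserts that each $\omega^i$-part of $\Sel_{\ell^\infty}(E/F_\infty)$ is cotorsion over $\Z_\ell[[\Gal(F_\infty/F(\mu_\ell))]]$.

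\section{A reciprocity criterion}\label{recip}

In this section $X$ is a smooth, projective, geometrically connected curve with Jacobian $J$. We put $\sT=H^1(\bar X,\Z_\ell)$ and $\sV=\sT\otimes\Q$, and $N$ denotes a power of $\ell$.

\begin{lemma}\label{local}
Let $X$ be defined over a finite extension $k$ of $\Q_p$, where $p=\ell$ is allowed. Let $\chi$ generate the unramified classes in $H^1(k,\Z_\ell)$.
\begin{enumerate}
\item Every class in $H^1_f(k,\sV)$ is a $\Q_\ell$-multiple of $\chi\cup\gamma$, for some $\gamma\in H^1(X,\Z_\ell)$ that vanishes at all closed points.
\item Let $c\in H^2(X,\mu_N^{\otimes2})$ extend the Galois symbol of $\xi\in K_2(k(X))$. Suppose that the tame symbols of $\xi$ along the components of the special fibre of a regular proper model are roots of unity. Then $c\cup\chi\cup\gamma=0$ for every $\gamma$ as in~(1).
\end{enumerate}
\end{lemma}

\begin{proof}
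(1) Over a finite extension $k'$ the curve has a split semistable model. Let $\sV_0\subset\sV$ be the cohomology of its dual graph. The quotient $\sV/\sV_0$ is an extension of copies of $\Q_\ell(-1)$ by the $H^1$ of an Abelian variety with good reduction, so it has no invariants. Hence $H^0(k',\sV)=\sV_0$, and $H^1(k',\sV_0)$ injects into $H^1(k',\sV)$. It follows that cup product with $\chi$ embeds $H^0(k,\sV)$ in $H^1_f(k,\sV)$. These two spaces have the same dimension, also for $p=\ell$, because $\mathrm{Fil}^0H^1_{\rm dR}=H^1_{\rm dR}$. Classes coming from the dual graph vanish at all closed points, and so do their corestrictions to $k$, which span $H^0(k,\sV)$.

(2) By Kato \cite[Proposition~5.2]{Ka86}, a class in $H^3(k(X),\mu_N^{\otimes2})$ is zero if its residues vanish at all closed points of $X$ and along all components of the special fibre. The residue of $c\cup\chi$ along a component is the cup product of $\chi$ with the tame symbol of $\xi$, up to sign. It comes from the Brauer group of a finite field, so it is zero. Therefore $c\cup\chi$ is a sum of Gysin images from closed points, and we conclude by the projection formula.
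\end{proof}

By local duality we obtain the following.

\begin{corollary}\label{intf}
The map $\reg_\ell$ sends $\INTE$ to $H^1_f(F,V(1))$.
\end{corollary}

Now let $X$ be hyperelliptic, with involution $\iota$, over a totally imaginary number field $k$. Let $\Sigma$ be a finite set of primes containing $\ell$ and the primes below the bad places. By Lemma~\ref{local}(1), any class in $H^1_f(k,\sV)$ has a non-zero multiple that lifts to a class $\beta\in H^1(k,\sT)$ which is unramified outside $\Sigma$ and of the form $\chi\cup\gamma$ above $\Sigma$. Fix such a $\beta$. For $v$ not above $\Sigma$ it defines a character
\[
\theta_v\in\sT/(\mathrm{Frob}_v-1)\sT=\mathrm{Hom}(J(\F_v),\Q_\ell/\Z_\ell).
\]

Call $\xi\in K_2(k(X))$ \emph{admissible} if, on every regular proper model, its tame symbols along the components of the fibres above $\Sigma$ are roots of unity. We write the group $\bigoplus_Qk(Q)^\times$ additively, with generators $(Q,u)$, where $Q$ runs through the closed points of $X$. Let $\cV$ be its quotient by the tame symbols of admissible elements, tensored with $\Q$. For $v$ not above $\Sigma$, let $\partial_v(Q,u)$ be the push-forward to the special fibre $X_v$ of the part of the divisor of $u$ that lies above $v$.

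\begin{prop}\label{criterion}
Suppose that $\zeta\in\bigoplus_Qk(Q)^\times$ satisfies $\iota\zeta=-\zeta$ and vanishes in $\cV$. Then $2\sum_v\theta_v(\partial_v\zeta)=0$, the sum being over the $v$ not above $\Sigma$.
\end{prop}

\begin{proof}
After multiplying $\zeta$ by an integer prime to $\ell$, we may assume that $N\zeta$ is the tame symbol of an admissible $\xi$. The Galois symbol of $\xi$ then extends to some $c\in H^2(X,\mu_N^{\otimes2})$. As $c-\iota c$ vanishes on $\bar X$, it defines $\bar c\in H^1(k,J[N](1))$. The local invariants of $\bar c\cup\beta\in H^2(k,\mu_N)$ add up to zero. Those above $\Sigma$ vanish, by Lemma~\ref{local}(2) and the multiplicativity of the Hochschild--Serre spectral sequence.

For any other $v$, let $t_v$ be the tame symbol of $\xi-\iota\xi$ along $X_v$. Its divisor is $-2N\partial_v\zeta$, because the divisors of the tame symbols on a model add up to zero. The residue of $\bar c$ in $J(\F_v)[N]$ is the class of $\frac1N\mathrm{div}(t_v)$. So the invariant at $v$ is $2\theta_v(\partial_v\zeta)$, up to a sign independent of $v$.
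\end{proof}

\section{The $\ell$-adic regulator in the families}\label{families}

\subsection{The families}
Each family in \cite[Theorems~4.13 and~6.10]{BJLR} consists of an elliptic curve $\cE$ over an open subscheme $\cB$ of $\operatorname{Spec}\Z[u]$, elements $\alpha_1,\dots,\alpha_d$ in $K_2^T$ of its generic fibre, and a polynomial $f_a(u)\in\Z[a,u]$, monic of degree $d=3$ or $4$ in $u$. The parameter $a$ runs through $\Z$ or an arithmetic progression. We put $F=\Q[u]/(f_a)$ and let $E$ be the fibre of $\cE$ over $F$. We need only the following properties, which are established in those theorems and in \cite[Lemma~4.8]{BJLR}, together with their proofs.
\begin{enumerate}
\item[(F1)] For $|a|\gg0$, $F$ is a totally real field and the $\alpha_j$ specialise to $\INTE$.
\item[(F2)] Each root $u_\sigma(a)$ of $f_a$ is a Laurent series in $1/a$. As $a\to\infty$ it tends to a point $c_\sigma\in\mathbb P^1(\Q)$ at which $\cE$ has multiplicative reduction.
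\item[(F3)] The real regulator of the $\alpha_j$, which is computed on the vanishing cycles at the $c_\sigma$, is asymptotic to a non-zero multiple of $\log^d|a|$.
\end{enumerate}
We say that $a$ is \emph{good at $\ell$} if $f_a$ is separable modulo $\ell$ and its roots lie in $\cB(\bar\F_\ell)$. This depends only on $a$ modulo $\ell$.

For each point of $\cB(\bar\F_\ell)$, fix a non-zero $\bar\Q_\ell$-linear form on the crystalline $H^1$ of the fibre, vanishing on the unit root line if the fibre is ordinary. These forms define $R_\ell=R_\ell(a)$ for all good $a$.

\subsection{Non-vanishing of the regulator}

\begin{prop}\label{nonzero}
We have $R_\ell(a)\ne0$ for all but finitely many $a$ that are good at $\ell$.
\end{prop}

\begin{proof}
The tame symbol of $\alpha_j$ along the inverse image of a prime divisor of $\cB$ has no zeros or poles on the generic fibre over that divisor, so it is fixed by $[-1]$. Replace $\alpha_j$ by $\alpha_j-[-1]^*\alpha_j$, which doubles its images under the regulator maps. Then all its tame symbols on $\cE$ vanish, and it comes from $K_2(\cE)\otimes\Q$. Write
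\[
\dlog\alpha_j=\varphi_j(u)\,du\wedge\eta,
\]
where $\eta$ is an invariant differential and $\varphi_j\in\Q(u)$.

Let $D$ be a residue disc of $\cB$ over an unramified extension of $\Z_\ell$, and let $E_0$ be the corresponding special fibre. We claim that the classes $\nu(\alpha_j)\in H^1_{\rm dR}(\cE_u)$ for $u\in D$ form an analytic section, with
\begin{equation}\label{ode}
\nabla\nu(\alpha_j)=\pm\varphi_j(u)\,du\otimes\eta .
\end{equation}
This is known (compare \cite{AM}), and we recall the reason. By \cite[Proposition~9.11]{Bes}, $\nu$ is the rigid syntomic regulator. The syntomic class of $\alpha_j$ on $\cE$ consists of $\dlog\alpha_j$ and a primitive of $(1-\ell^{-2}\mathrm{Frob})\dlog\alpha_j$ in the rigid complex. The operator $1-\ell^{-2}\mathrm{Frob}$ is invertible on the rigid cohomology of $E_0$, which is computed by the de Rham complex of its tube $\cE|_D$. We thus obtain a primitive of $\dlog\alpha_j$ on $\cE|_D$. By functoriality its restriction to $\cE_u$ represents $\pm\nu(\alpha_j)$, and this gives~\eqref{ode}.

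Fix a good $a_0$. The roots $u_\sigma(a)$ are power series in $a-a_0$ with $\ell$-adically integral coefficients, and the forms $l_\sigma$ are horizontal. By \eqref{ode}, the entries $R_{\sigma j}(a)$ of the regulator matrix converge for $|a-a_0|_\ell<1$ and satisfy
\begin{equation}\label{entries}
dR_{\sigma j}=\Omega_\sigma\,\varphi_j(u_\sigma)\,du_\sigma,\qquad \Omega_\sigma=\pm l_\sigma(\eta).
\end{equation}
Here $\Omega_\sigma$ is a solution of the Picard--Fuchs equation. It is non-zero, because $\cE$ is not isotrivial, so that $\eta$ and its derivative generically span $H^1_{\rm dR}$. A non-zero power series that converges on the open unit disc has finitely many zeros in $\ell\Z_\ell$. So it suffices to show that $\det(R_{\sigma j})$ is non-zero as a formal power series.

Choose an isomorphism $\bar\Q_\ell\cong\C$. Since our series solve linear differential equations at a non-singular point, they become convergent complex series. Continue them along a path in the $a$-plane that ends along the positive real axis. The $u_\sigma$ become the $d$ branches of (F2), and the $\Omega_\sigma$ remain non-zero.

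The right-hand side of \eqref{entries} does not depend on the choice of $\eta$, so near $c_\sigma$ we may take $\eta$ to be a N\'eron differential defined over $\Q$. As $\dlog\alpha_j$ has logarithmic poles, and the reduction is multiplicative,
\[
\varphi_j(u_\sigma)\,du_\sigma=\bigl(\varrho_{\sigma j}+O(a^{-1})\bigr)\frac{da}a,\qquad
\Omega_\sigma=A_\sigma+B_\sigma\log a+O(a^{-1}\log a),
\]
with $\varrho_{\sigma j}\in\Q$ and $(A_\sigma,B_\sigma)\ne(0,0)$. Whatever the constants of integration are, we find
\[
R_{\sigma j}=\varrho_{\sigma j}\bigl(A_\sigma\log a+\tfrac12B_\sigma\log^2a\bigr)+O(1).
\]
The entries of the real regulator also satisfy \eqref{entries}, with $2\pi\Omega_\sigma$ replaced by the imaginary part of the period of $\eta$ on the vanishing cycle. They are therefore of the form $A'_\sigma\varrho_{\sigma j}\log a+O(1)$, and (F3) shows that $\det(\varrho_{\sigma j})\ne0$. Hence $\det(R_{\sigma j})$ tends to infinity with $a$.
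\end{proof}

\subsection{The main result}
The other ingredient is an upper bound that does not depend on the families. It is proved in Sections~\ref{vanishing} and~\ref{counting}.

\begin{theorem}\label{upper}
If $E$ is an elliptic curve over a totally real field $F$, then $H^1_f(F,V(-1))=0$.
\end{theorem}

\begin{theorem}\label{main}
Consider a family satisfying \textup{(F1)--(F3)}, for instance any family of \cite[Theorems~4.13 and~6.10]{BJLR}, and let $\ell$ be an odd prime. The following hold for all but finitely many $a$ that are good at $\ell$.
\begin{enumerate}
\item The $\ell$-adic regulator of $\alpha_1,\dots,\alpha_d$ is non-zero, and their classes form a basis of $H^1_f(F,V(1))$.
\item If $\Lambda$ is the quotient of $\INTE$ by its torsion, then $\Lambda/\ell^n\Lambda\cong(\Z/\ell^n)^d$ for all $n$.
\item $H^2(G_S,V(-1))=0$.
\item If $E$ is ordinary above $\ell$, then the $\omega^{-1}$-part of $\Sel_{\ell^\infty}(E/F_\infty)$ is cotorsion. In particular, the $\omega^{-1}$-part of $E(F_\infty)\otimes\Q_\ell$ has finite dimension.
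\end{enumerate}
\end{theorem}

\begin{proof}
(1) The classes lie in $H^1_f(F,V(1))$ by Corollary~\ref{intf}, and are independent by Proposition~\ref{nonzero}. This space has dimension $d$ by Theorem~\ref{upper} and~\eqref{euler}.

(2) The image of $\Lambda$ in $H^1_f(F,V(1))$ spans a $\Z_\ell$-lattice $I$ of rank $d$. As $\Lambda/\ell^n\Lambda$ is free over $\Z/\ell^n$, of rank independent of $n$, it suffices to bound the exponent of the kernel of the surjection $\Lambda/\ell^n\Lambda\to I/\ell^nI$. Let $\alpha$ be in this kernel. The roots of unity in $F$ and the torsion of $H^1(F,T(1))$ are finite. So \eqref{split} gives $m\alpha\in\ell^n\alpha'+K_2(F)$, with $\alpha'\in K_2^T(E)$ and $m$ independent of $\alpha$ and $n$. The group $K_2^T(E)/(\INTE+K_2(F))$ is finitely generated \cite[Section~3]{BJLR}; let $m'$ be the order of its torsion. Since $K_2(F)$ is torsion, $mm'\alpha\in\ell^n\Lambda$.

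(3) We have $H^0(F_v,V(1))=0$, and hence $H^2(F_v,V(-1))=0$, for all finite $v$. By Poitou--Tate duality, $H^2(G_S,V(-1))$ is then dual to the space of classes in $H^1(G_S,V(1))$ that are locally trivial at $S$. Such a class is a combination of the $\alpha_j$ by (1), and it vanishes because $R_\ell\ne0$.

(4) Put $\Gamma=\Gal(F_\infty/F)$. It suffices to show that $\Sel_{\ell^\infty}(E/F_\infty)(1)^\Gamma$ is finite. As $\Gamma$ has $\ell$-cohomological dimension one, each element of this group lifts to $H^1(G_S,E[\ell^\infty](1))$. For $v\in S$ prime to $\ell$, the lift becomes trivial over $F_v(\mu_{\ell^\infty})$. For $v\mid\ell$, so does its image in $H^1(F_v,\tilde E[\ell^\infty](1))$, where $\tilde E$ is the reduction. In both cases the kernel of restriction is finite, because the corresponding $H^0$ over $F_v$ is finite.

If our group were infinite, there would therefore be a non-zero class in $H^1_f(F,V(1))$ that vanishes in $H^1(F_v,V_\ell\tilde E(1))$ for all $v\mid\ell$. Under the logarithm, the map to this last space is the quotient by the unit root line. This contradicts~(1).
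\end{proof}

\section{Vanishing of the dual Selmer group}\label{vanishing}

In this section we prove Theorem~\ref{upper}. Let $\OO$ be the ring of integers of $F$, and put $k=F(i)$. The twist of $E$ by $-1$ has a model $y^2=P(t)$, where $P\in\OO[t]$ has degree $4$, totally positive leading coefficient and $P(0)\ne0$. To find it, move to infinity a value of the Weierstra\ss{} coordinate at which the cubic is totally positive. Let $X$ be the curve of genus $3$ with affine ring
\[
\cA=\OO[x,y]/(y^2-P(x^2)).
\]
Let $\infty$ be the polar divisor of $x$, and put $\tau(x,y)=(-x,y)$ and $\Pi=(1+\tau)(1-\iota)$.

Suppose that $H^1_f(F,V(-1))\ne0$. Pulling back to $X_k$, we get a class $\beta$ of infinite order as in Section~\ref{recip}, which is fixed by $\tau$ and negated both by $\iota$ and by the conjugation of $k/F$. We shall contradict Proposition~\ref{criterion}.

\subsection{Two relations}
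We use a large integer $r$, a small $\rho>0$ and a parameter $Y\to\infty$, chosen in this order. Implied constants may depend on $X$ and $r$ but not on $\rho$, and $o(1)$ refers to $Y\to\infty$ with $\rho$ fixed. Put
\[
Y_j=10^jY\quad(1\le j\le r),\qquad H=Y^{10},\qquad g(x)=\prod_{j=1}^9(x-j),\qquad W=\prod_{p\le1/\rho}p .
\]
We assume that the primes in $\Sigma$ divide $W$. Define $M$ by $(M|g(i)|)^{4d}=Y_1\cdots Y_r$, and take $r$ so large that $M\ge H^{100}$.

Let $\cG$ be the set of $G=G_0(x)+yG_1(x)$ in $\cA$ such that $\deg G_0\le9$, $\deg G_1\le5$, $G\equiv1\bmod W$, and the coefficients of
\[
M^{-1}G_0(Hx)-g(x)\quad\text{and}\quad M^{-1}H^4G_1(Hx)
\]
have coordinates in $[-\rho,\rho]$ in a fixed $\Z$-basis of $\OO$. The poles of $G$ are bounded by $9\infty$. At each real place, $G$ changes sign nine times on each of the branches $y=\pm\sqrt{P(x^2)}$. So its $18$ zeros are simple and totally real.

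We also use integers $n\in[H,(1+\rho)H]$. The number $P(-n^2)$ is totally positive, and for large $n$ it is not a square in $F$, by Faltings' theorem. Hence $x=in$ defines a closed point $Q_n$ of $X_k$, whose residue field $K_n$ is a CM field. The ring $R_n=\cA/(x^2+n^2)$ is an order in $K_n$, on which $\tau$ acts as complex conjugation. Let $G_{(n)}$ be the image of $G$ in $R_n$. Its norm is $(1+O(\rho))Y_1\cdots Y_r$.

A \emph{marked point of type $j$} is a maximal ideal $z$ of $\cA$ with $xy\notin z$, whose residue field is $\F_p$ for a prime $p=p_z\equiv1\bmod4$ such that $t_z=\log(p/Y_j)$ lies in $(-1,1)$. We say that $G$ \emph{passes through} $z$ if $G\in z$, and that $n$ does if $x^2+n^2\in z$. Fix a square root $i_p$ of $-1$ in each $\F_p$. If $n$ passes through $z$, define $s(n,z)=\pm1$ by $x(z)=s(n,z)\,i_pn$. We call $(n,G)$ a \emph{smooth pair} if
\[
G_{(n)}R_n=z_1\cdots z_r
\]
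with $z_j$ a marked point of type $j$.

In a CM field $K$, a unit of absolute value one is a root of unity. So for each prime $\PP$ there is a unique $u_\PP\in K^\times\otimes\Q$ with $u_\PP\bar u_\PP=1$ and divisor $\PP-\bar\PP$. If $n$ passes through $z$, let $\PP$ be that one of the primes $z,\tau z$ of $K_n$ at which $i\equiv i_p$, and put
\[
A(n,z)=\Pi(Q_n,u_\PP)\in\cV .
\]
Then $A(n,\tau z)=A(n,z)$ and $s(n,\tau z)=-s(n,z)$. If $\cA/(G)$ is a discrete valuation ring of characteristic zero at $z$, then $z$ is a place of the residue field $F(Q)$ of a unique zero $Q$ of $G$. Let $\PP$ be the prime of $F(Q)(i)$ above $z$ at which $i\equiv i_p$, and put
\[
B(G,z)=\Pi(Q,u_\PP)\in\cV .
\]

\begin{lemma}\label{relations}
(1) For a smooth pair $(n,G)$ we have, in $\cV$,
\[
\Pi\bigl(Q_n,G_{(n)}/\bar G_{(n)}\bigr)=\sum_js(n,z_j)A(n,z_j)=\sum_js(n,z_j)B(G,z_j).
\]

(2) If $G$ passes through exactly $18$ marked points above a prime $\pp$ of $\OO$, then the sum of the $B(G,z)$ over these points is zero.
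\end{lemma}

\begin{proof}
(1) The first equality follows by comparing divisors. Put $f=(x-in)/(x+in)$, and consider a valuation with residue characteristic in $\Sigma$. If $x$ is integral there then $G\equiv1$, and otherwise $f\equiv1$. So $\{G,f\}$ is admissible. As $f=1$ at the poles of $G$, its tame symbol is
\[
(Q_n,G)-(\tau Q_n,G)-\sum_{G(Q)=0}(Q,f).
\]
The ring $\cA/(G,x^2+n^2)$ is the product of the residue fields of the $z_j$. So $x^2+n^2$ is a uniformiser of $\cA/(G)$ at each $z_j$ and a unit elsewhere. Hence the divisor of $f$ on the zeros of $G$ is $\sum_js(n,z_j)(\PP_j-\bar\PP_j)$, with $\PP_j$ as in the definition of $B(G,z_j)$. Now apply $\Pi$.

(2) Let $v$ be the prime of $k$ above $\pp$ at which $i\equiv i_p$. A multiple of $\{G,u_v\}$ is admissible. The contribution of the poles of $G$ to its tame symbol is fixed by $\iota$, hence killed by $\Pi$. By Hensel's lemma the $18$ marked points account for all places above $\pp$ of the zeros of $G$. The relation follows.
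\end{proof}

\subsection{Counting smooth pairs}
Fix a smooth function $\phi$ with support $[-1,1]$, positive in the interior and of integral one. For a marked point $z$ put
\[
\lambda(z)=\phi(t_z)\frac{\log p_z}{p_z},\qquad \mu(z)=\frac{2\lambda(z)}{p_z}.
\]
The marked points of each type have $\mu$-mass $1+o(1)$. The marked points on a given $n$ have $\lambda$-mass $O(1)$. So do those on any $G$ that belongs to a smooth pair, since such a $G$ has at most $18$ zeros modulo each prime in our ranges.

Given constants $c_n>0$, put $w_n(G)=c_n\prod_j\lambda(z_j)$ if $(n,G)$ is smooth, and $w_n(G)=0$ otherwise. A \emph{block} is a set $Z$ of at most two marked points, of different types. If $n$ and $G$ pass through a block $Z$, we define $w_n^Z(G)$ by
\[
w_n(G)=\kappa_Z\,w_n^Z(G)\prod_{z\in Z}p_z\lambda(z),\qquad
\kappa_Z=\phi^{*(r-|Z|)}\Bigl(-\sum_{z\in Z}t_z\Bigr)\asymp1,
\]
where $\phi^{*m}$ is the $m$-fold convolution.

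\begin{prop}\label{count}
Let $r$ be large enough in terms of $X$. After discarding the marked points above $O(Y^{1/2})$ primes, one can choose a set $\cN$ of integers in $[H,(1+\rho)H]$ and constants $c_n$ with the following properties.
\begin{enumerate}
\item For each block $Z$, the set $\cN$ contains all but a proportion $o(1)$ of each residue class modulo $\prod_{z\in Z}p_z$ in the interval. Moreover $w_n^Z\le(\log Y)^{O(1)}$.
\item Let $m\le3$, and let $Z_1,\dots,Z_m$ be blocks whose union $Z$ consists of at most four points, above distinct rational primes. Fix $n_1\in\cN$ passing through $Z_1$ and through no other point of $Z$. For $2\le j\le m$, fix a residue class modulo $\prod_{z\in Z_j}p_z$ of integers passing through $Z_j$, and let $n_j$ run through its intersection with $\cN$. Then
\[
\EE_{n_2,\dots,n_m}\Bigl|\EE_G\prod_{j=1}^mw_{n_j}^{Z_j}(G)-1\Bigr|\ll\rho,
\]
where $\EE$ denotes an average and $G$ runs through the elements of $\cG$ that pass through $Z$.
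\end{enumerate}
\end{prop}

The proof is in Section~\ref{counting}. From now on $n\in\cN$. For a function $\Phi$ on smooth pairs, put $\int\Phi=\EE_{n,G}\,w_n(G)\Phi(n,G)$. This measure has total mass $\asymp1$, and probabilities refer to its normalisation. Let $\EE_Z$ be the average over all $n$ and $G$ that pass through a block $Z$. A proportion $(2+o(1))/p_z$ of the $n$ and $(1+o(1))/p_z$ of the $G$ pass through $z$, and similarly for two points. Therefore
\begin{equation}\label{disint}
\int\Phi\cdot1_{Z\subset\{z_1,\dots,z_r\}}=(1+o(1))\,\kappa_Z\prod_{z\in Z}\mu(z)\cdot\EE_Z[w^Z\Phi].
\end{equation}

By Proposition~\ref{count}(2) with $m\le2$, we have $\EE_{n'}|\EE_G(w_n^Z-1)(w_{n'}^Z-1)|\ll\rho$ for every $n$ through $Z$. Schur's test then gives, for all real functions $h_1(n)$ and $h_2(G)$,
\begin{equation}\label{mixing}
\bigl|\EE_Z[(w^Z-1)h_1h_2]\bigr|\ll\rho^{1/2}\,\EE_Z[h_1^2+h_2^2].
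\end{equation}

For a fixed $G$ we have less control, and we must discard some pairs $(G,z)$. The $n$ through $Z$ form $2^{|Z|}$ residue classes, distinguished by the signs $s(n,z)$. For $G$ through $Z$, let $\Delta_Z(G)$ be the maximum of $|\EE_nw_n^Z(G)-1|$ over these classes. Put
\[
D(G,z)=\Delta_{\{z\}}(G)+\sum_{z'}\lambda(z')\Delta_{\{z,z'\}}(G),\qquad D(G)=\sum_z\lambda(z)D(G,z),
\]
where $z$ and $z'$ lie on $G$ and have different types. Let $\ve=\rho^{1/8}$. We call $(G,z)$ \emph{regular} if $D(G,z)\le\ve$ and $D(G)\le\ve^2$. A regular $(G,z)$ occurs in some smooth pair, so $B(G,z)$ is defined.

\begin{lemma}\label{prune}
Conditionally on any value of $(n,z_j)$, or on any regular value of $(G,z_j)$, the probability that some $(G,z_{j'})$ is irregular is $O(\ve)$. For every $z$, the pair $(G,z)$ is regular for all but a proportion $O(\ve)$ of the $G$ through $z$.
\end{lemma}

\begin{proof}
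Condition on $n$ and on $Z_1=\{z_j,z_{j'}\}$. On expanding the square, Proposition~\ref{count}(2) gives $\EE_G[w_n^{Z_1}\Delta_{Z_2}^2]\ll\rho$ for each block $Z_2$ to which it applies, with $G$ running through the functions through $Z_1\cup Z_2$. Every other block on $G$ contains a point outside $Z_1$ that lies above one of $p_{z_1},\dots,p_{z_r}$. The points of $G$ above these primes have $\lambda$-mass $O(Y^{-1}\log Y)$, so those blocks contribute $o(1)$. As $\sum_z\lambda(z)/p_z\ll1$, the Cauchy--Schwarz inequality shows that $D(G,z_{j'})$ and $D(G)$ have conditional expectation $O(\rho^{1/2})$. Markov's inequality gives the claim for $(n,z_j)$.

Now let $(G,z_j)$ be regular. By \eqref{disint}, a point $z'$ of another type on $G$ occurs with conditional probability $O(\lambda(z')(1+\Delta_{\{z_j,z'\}}(G)))$. The sum over the $z'$ with $(G,z')$ irregular is $O(D(G)/\ve+D(G,z_j))=O(\ve)$.

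Finally, the first claim shows that the regular $(G,z)$ contribute $1-O(\ve)$ to $\EE_{\{z\}}w^{\{z\}}$. Each of them has $\EE_nw_n^{\{z\}}(G)\le1+\ve$, and the last claim follows.
\end{proof}

\subsection{Solving the relations}
Let $\psi(z)\in\cV$ be the average of $A(n,z)$ over the $n$ through $z$. Note that $\psi(\tau z)=\psi(z)$.

\begin{prop}\label{rigid}
If $\rho$ is small and $Y$ is large, then $A(n,z)=\psi(z)$ for all $n$ through $z$, and $B(G,z)=\psi(z)$ for all regular $(G,z)$.
\end{prop}

\begin{proof}
Apply any linear form $\cV\to\Q$ to $A-\psi$ and $B-\psi$, and call the results $a(n,z)$ and $b(G,z)$. Set $b(G,z)=0$ if $(G,z)$ is irregular. We must show that
\[
\mathcal S=\sum_z\mu(z)\,\EE_{\{z\}}[a(n,z)^2+b(G,z)^2]
\]
is zero. On a smooth pair, write $s_j,a_j,b_j$ for the values of $s,a,b$ at $z_j$. By Lemma~\ref{relations}(1), the sum $\sum_js_j(a_j-b_j)$ vanishes when all $(G,z_j)$ are regular. So Lemma~\ref{prune} gives
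\begin{equation}\label{small}
\int\Bigl(\sum_js_j(a_j-b_j)\Bigr)^2\ll\ve\mathcal S .
\end{equation}
We expand the square and use \eqref{disint}. The terms $\int a_j^2$ and $\int b_j^2$ have sum $\asymp\mathcal S$. We show that every other term is $O(\ve\mathcal S)$. Below $j\ne j'$, and $Z=\{z,z'\}$ runs through the blocks with $z$ of type $j$ and $z'$ of type $j'$. The bounds on the $\lambda$-mass of the points on $n$ and on $G$ give
\begin{equation}\label{mass}
\sum_Z\mu(z)\mu(z')\,\EE_Z[a(n,z)^2+b(G,z)^2]\ll\mathcal S .
\end{equation}

\noindent$\bullet$ The term $\int a_jb_j$. For fixed $z$ the function $a(n,z)$ has average zero, so \eqref{mixing} gives the bound $O(\rho^{1/2}\mathcal S)$.

\noindent$\bullet$ The term $\int s_js_{j'}a_ja_{j'}$. We average over $G$ first. By Proposition~\ref{count}(2) with $m=1$ and by \eqref{mass}, replacing $w^Z$ by $1$ costs $O(\rho\mathcal S)$. The remaining sum is zero, because $z\mapsto\tau z$ preserves $\mu$, $\kappa_Z$ and $a$ and changes the sign of $s$.

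\noindent$\bullet$ The term $\int s_js_{j'}b_jb_{j'}$. We average over $n$ first. The four choices of signs are asymptotically equally frequent, so $|\EE_n[s(n,z)s(n,z')w_n^Z(G)]|\le\Delta_Z(G)+o(1)$. The term is therefore
\[
\ll\sum_z\mu(z)\,\EE_{\{z\}}\bigl[b(G,z)^2(D(G,z)+o(1))\bigr]\ll\ve\mathcal S .
\]

\noindent$\bullet$ The term $\int s_js_{j'}a_jb_{j'}$. By \eqref{mixing} and \eqref{mass} we may replace $w^Z$ by $1$, after which the averages over $n$ and $G$ separate. Fix $z$ and put $h(n)=s(n,z)a(n,z)$. The $n$ through $z$ lie in two progressions, each with more than $Y^3$ terms, so the large sieve gives
\[
\sum_{p'}p'\sum_{c\bmod p'}\Bigl|\EE_{\{z\}}[h\,1_{n\equiv c}]-\frac1{p'}\EE_{\{z\}}h\Bigr|^2\ll\EE_{\{z\}}h^2,
\]
with $p'$ running through the primes of type $j'$. The sign $s(n,z')$ takes opposite values on the two classes through $z'$, and each class arises from $O(1)$ points $z'$. Hence
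\[
\sum_{z'}\mu(z')\,\bigl|\EE_Z[s(n,z')h(n)]\bigr|^2\ll\frac{\log Y}Y\,\EE_{\{z\}}h^2 .
\]
By the Cauchy--Schwarz inequality and \eqref{mass}, what remains of the term is $o(1)\mathcal S$.

Comparing with \eqref{small}, we get $\mathcal S\ll\ve\mathcal S$, and so $\mathcal S=0$.
\end{proof}

\begin{lemma}\label{psi}
Above each prime $\pp$ of $\OO$, we have $\psi(z)=0$ for all but a proportion $O(\ve^{1/2})$ of the marked points.
\end{lemma}

\begin{proof}
Choose $(z_1,\dots,z_{18})$ uniformly among the tuples in $X(\F_\pp)$ whose sum is linearly equivalent to $9\infty$. By Weil's bound, a character of the Picard group that is non-trivial on $J(\F_\pp)$ has sum $O(p^{1/2})$ over $X(\F_\pp)$. As $\#J(\F_\pp)\ll p^3$, any two entries of the tuple take any given values with probability $(1+o(1))p^{-2}$.

The reduction of $G\in\cG$ is equidistributed in the $16$-dimensional space $H^0(X_\pp,9\infty)$, and a proportion $\gg1$ of this space has $18$ distinct rational zeros. By Lemma~\ref{prune}, only a proportion $O(\ve)$ of the $G$ have an irregular $(G,z)$ with $z$ above $\pp$. So Lemma~\ref{relations}(2) and Proposition~\ref{rigid} show that $\sum_j\psi(z_j)=0$ with probability $1-O(\ve)$.

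Let $\mathcal Z$ be the set of marked points $z$ above $\pp$ for which this probability, conditional on $z_1=z$, is at least $1-\ve^{1/2}$. Its complement has proportion $O(\ve^{1/2})$. Let $h$ be the composite of $\psi$ with a linear form on $\mathcal Z$, and zero elsewhere. Conditionally on $z_j=z\in\mathcal Z$, we have $\sum_{j'}h(z_{j'})=0$ with probability $1-O(\ve^{1/2})$. Therefore
\[
(18-o(1))\,\EE h^2\le\EE\Bigl(\sum_jh(z_j)\Bigr)^2\ll\ve^{1/2}\,\EE h^2,
\]
where the first inequality comes from pairwise independence. Thus $h=0$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{upper}}
For a smooth pair, put $\zeta=\Pi(Q_n,G_{(n)}/\bar G_{(n)})$. By Lemma~\ref{relations}(1), Proposition~\ref{rigid} and Lemma~\ref{psi}, $\zeta$ vanishes in $\cV$ with probability $1-O(\ve^{1/2})$. Let $v_j$ be the place of $k$ below the prime $z_j$ of $K_n$. Then $\partial_v\zeta$ equals $\Pi z_j$ at $v_j$ and $-\Pi z_j$ at $\bar v_j$, and it is zero at all other places. The symmetries of $\beta$ give $\theta_{\bar v}=-\theta_v$ and $\theta_v\circ\tau=\theta_v$. So Proposition~\ref{criterion} yields
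\begin{equation}\label{final}
8\sum_{j=1}^r\theta_{v_j}(z_j-\iota z_j)=0\qquad\text{with probability }1-O(\ve^{1/2}).
\end{equation}

Given $e\ge1$, call a marked point $z$ \emph{active} if $8\ell^e\theta_v(z-\iota z)\ne0$, where $v$ is either place of $k$ above $z\cap\OO$. We estimate the $\mu$-mass of the active points of each type by Chebotarev's theorem. By Bogomolov~\cite{Bo}, the image $\Gamma$ of the Galois group in $\mathrm{GL}(\sT)$ contains an open group of scalars. This has two consequences.

First, the set where $\det(\sigma-1)=0$ has measure zero in $\Gamma$. An active point requires $\ell^e\mid\det(\mathrm{Frob}_v-1)$. So the upper limit of the mass as $Y\to\infty$ tends to zero as $e\to\infty$.

Second, $H^1(\Gamma,\sV)=0$. Since $\beta$ has infinite order, some $\sigma_0$ acts trivially on $\sT$ and has $\beta(\sigma_0)\ne0$. If $\mathrm{Frob}_v$ is close to $\sigma_0$, then $16\ell^e\theta_v\ne0$. The character $8\ell^e\theta_v\circ(1-\iota)$ of the Picard group is then non-trivial on $J(\F_v)$, so by Weil's bound at least a proportion $\frac12-o(1)$ of the points at $v$ are active. Hence for each $e$ the mass is bounded below by a positive constant independent of $\rho$.

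By \eqref{disint}, the probability that $z_j$ is active, given that $z_1$ is, is at most a constant times the mass of the active points of type $j$. So we can fix $e$ such that, with a probability bounded below independently of $\rho$, the point $z_1$ is active and $z_2,\dots,z_r$ are not. For such a pair the equation in \eqref{final} fails, as one sees on multiplying it by $\ell^e$. For small $\rho$ this is a contradiction. \qed

\section{Proof of the counting estimate}\label{counting}

It remains to prove Proposition~\ref{count}. The primes we use are small compared with the discriminant of $K_n$, so we must avoid the Hecke characters whose $L$-functions have zeros near the line $\operatorname{Re}s=1$. We put
\[
U=(\log Y)^{r+4d+1},\qquad \vartheta=U^{-4},
\]
and let $L$ be a sufficiently large power of $\log Y$, chosen after $r$.

\subsection{Exceptional conductors}
Let $\pi$ run through the cuspidal automorphic representations of $\mathrm{GL}_1$ and $\mathrm{GL}_2$ over $k$ whose central character is unitary and trivial on the diagonal $\R_{>0}$. Let $C(\pi)$ be the analytic conductor, and $f(\pi)$ the norm of the arithmetic conductor. We use two facts from \cite[Theorem~1.2 and the remarks after Theorem~1.1]{TZ}. There are $O(Q^5)$ representations with $C(\pi)\le Q$. Their $L$-functions have in total $O(Q^{c_0\delta})$ zeros with $\operatorname{Re}s>1-\delta$ and $|\operatorname{Im}s|\le Q$, where $c_0$ depends only on $d$.

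Let $h\in\Z[n]$ be the primitive squarefree polynomial with the same roots as $n\,\mathrm N_{F/\Q}P(-n^2)$. Let $q\le H^5$ be a positive multiple of $W$, and let $\chi$ be a Hecke character of $K_n$ that is trivial on $\R_{>0}$ and on the units of $\hat R_n$ congruent to $1$ modulo $q$. Its automorphic induction to $k$ is either cuspidal or a sum of two characters. Each constituent $\pi$ satisfies
\begin{equation}\label{cond}
f(\pi)\mid(q\,h(n))^{c_1}\quad\text{and}\quad f(\pi)\le Y^{c_1},
\end{equation}
where $c_1$ depends only on $X$. Indeed, the conductor of $\chi$ divides $q\operatorname{disc}(R_n)$, and $\operatorname{disc}(R_n)$ divides a fixed power of $Wh(n)$ when $\rho$ is small.

Fix $\delta>0$, small in terms of $c_0$ and $c_1$. Call $\pi$ \emph{exceptional} if $L\le C(\pi)\le Y^{2c_1}$ and $L(s,\pi)$ has a zero with $\operatorname{Re}s>1-\delta$ and $|\operatorname{Im}s|\le C(\pi)$. Let $\cF$ be the set of the $f(\pi)$ with $\pi$ exceptional and $f(\pi)\ge C(\pi)^{1/2}$. It has $O(Q^{2c_0\delta})$ elements up to $Q$, all between $L^{1/2}$ and $Y^{2c_1}$. We discard the marked points above the primes that divide an element of $\cF$. There are $O(Y^{1/2})$ such primes.

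Put $\kappa=1/(10c_1)$, and call an integer \emph{safe} if its greatest common divisor with each $f\in\cF$ is less than $f^\kappa$. Let $n$ run through a residue class as in Proposition~\ref{count}(1). The polynomial $h$ has $O(e^\delta)$ roots modulo any $e$. So the proportion of $n$ for which $h(n)$ is unsafe is
\[
\ll\sum_{f\in\cF}f^{2\delta}(f^{-\kappa}+Y^{-6})\ll L^{-\kappa/4}.
\]
The same bound holds for $n\pm n'$, uniformly in $n'$. We let $\cN$ be the set of $n$ for which $h(n)$ is safe.

For $t\in\R$ put
\[
S_j(\pi,t)=\sum_v a_\pi(v)\,\frac{\log p}{p^{1+it}}\,\phi\bigl(\log(p/Y_j)\bigr),
\]
where $v$ runs through the places of $k$ of prime norm $p$, and $a_\pi(v)$ is the Hecke eigenvalue. Put $Q_\pi=\max(C(\pi),L)$ and $\delta'=\delta/(4c_1)$. If $\pi$ is a non-trivial, non-exceptional constituent with $C(\pi)\le Y^{2c_1}$, then
\begin{equation}\label{primesum}
S_j(\pi,t)\ll Q_\pi^{-\delta'}\qquad(|t|\le Q_\pi/2).
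\end{equation}
For $C(\pi)\ge L$ this follows from the explicit formula, in which the zeros of height at most $C(\pi)$ contribute $O(Y^{-\delta}\log Y)$ and the others $O(C(\pi)^{-1})$. For $C(\pi)<L$ it follows from the classical zero-free region and Siegel's theorem for Hecke $L$-functions over fields of bounded degree. The estimate is unaffected by omitting $O(Y^{1/2})$ primes. We take $r$ so large that $\delta'(r-2)\ge7$.

\subsection{Smooth elements in progressions}
Write $K=K_n$ and $R=R_n$. Let $\delta_n(q)$ be the proportion of units in $R/qR$. Give $(K\otimes\R)^\times$ the measure $d^\times\alpha=d\alpha/\mathrm N\alpha$. The group $\mathbb A_K^\times/K^\times\hat R^\times$ is the product of $\R$, with coordinate $\log\mathrm N$, and a compact group, whose volume we call $V_n$. Put
\[
c_n=\delta_n(W)\,\frac{V_n}{\operatorname{covol}(R)}\,Y_1\cdots Y_r .
\]
By the class number formula for orders, $V_n/\operatorname{covol}(R)$ is the residue of $\zeta_K$ at $1$ times a factor that is at most $\prod_{p\mid\operatorname{disc}R}(1-1/p)^{-4d}$. It is therefore $O((\log Y)^{4d})$. Hence $w_n^Z\le U$, which completes the proof of Proposition~\ref{count}(1).

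We regard $w_n^Z$ as a function of $G_{(n)}\in R$. Fix a smooth, non-negative bump function $\Psi_0$ on $K\otimes\R\cong\C^{2d}$.

\begin{lemma}\label{progression}
Let $n\in\cN$ and $G\in\cG$ pass through a block $Z$. Put $\fa=\prod_{z\in Z}z\subset R$ and $\alpha_0=G_{(n)}$. Let $q\le H^5$ be a product of $W$, of primes below marked points and of at most four safe positive integers, with $p_z^2\mid q$ for $z\in Z$. Suppose that $\alpha_0\fa^{-1}$ is prime to $q$. Then the average of $w_n^Z$ over $\alpha_0+qR$, with weight $\Psi(\alpha)=\Psi_0((\alpha-\alpha_0)/\vartheta^3M)$, is
\[
(1+O(\rho))\,\delta_n(W)/\delta_n(q).
\]
\end{lemma}

\begin{proof}
Let $\mathcal U$ be the group of units of $\hat R$ congruent to $1$ modulo $q\fa^{-1}$. Its index in $\hat R^\times$ is $q^{4d}\delta_n(q)/\mathrm N\fa$. Let $\mathfrak b$ be a product of marked points prime to $q$, one of each type that does not occur in $Z$. The conditions $\alpha R=\fa\mathfrak b$ and $\alpha\equiv\alpha_0\bmod q$ say that $\alpha$ lies in a given coset of $\mathcal U$ in the finite ideles. We sum $\Psi(\alpha)$ over these $\alpha$ by Fourier inversion on $\mathbb A_K^\times/K^\times\mathcal U$, and then sum over $\mathfrak b$ with weight $\prod_{z\mid\mathfrak b}\lambda(z)$.

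The characters of this group are the $\chi|\cdot|^{it}$, with $\chi$ trivial on $\R_{>0}$. Up to a factor of absolute value one, such a character contributes the Mellin transform of $\Psi$ times a product of at least $r-2$ sums over primes. Each of these is, up to omitted primes, the sum of $S_j(\pi,t)$ over the constituents $\pi$ of $\chi$. Relative to $\int\Psi\,d^\times\alpha$, the Mellin transform is $O_A((1+\vartheta^3\xi)^{-A})$ for every $A$, where $\xi$ is the size of the Archimedean parameters of $\chi|\cdot|^{it}$.

By \eqref{cond} and the choice of $\kappa$, no constituent has $f(\pi)\in\cF$. So if a constituent is exceptional, or has $C(\pi)>Y^{2c_1}$, then $f(\pi)<C(\pi)^{1/2}$, and $\xi$ is at least a fixed power of $Q_\pi$.

Let $\chi\ne1$. Its constituents are non-trivial; let $\pi$ be one of least conductor. Each $\pi$ arises from at most two $\chi$. If \eqref{primesum} applies to all constituents, the product of the sums over primes is $O(Q_\pi^{-7})$. If it does not, $\xi$ is at least a fixed power of $Q_\pi$, and the Mellin transform gives the same saving because $L$ is large. After integration over $t$, the relative contribution of all $\chi\ne1$ is
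\[
\ll\vartheta^{-3}\sum_\pi Q_\pi^{-7}\ll\vartheta^{-3}L^{-2}=o(1).
\]

For $\chi=1$ the constituents are the trivial character, to which the prime ideal theorem applies, and the quadratic character of $K/k$, to which \eqref{primesum} applies. We conclude that
\[
\sum_{\alpha\equiv\alpha_0}\Psi(\alpha)\prod_{z\mid\mathfrak b}\lambda(z)=
\frac{\mathrm N\fa}{V_nq^{4d}\delta_n(q)}\int\Psi(\alpha)\Bigl(\phi^{*(r-|Z|)}\Bigl(\log\frac{\mathrm N\alpha}{Y_1\cdots Y_r}-\sum_{z\in Z}t_z\Bigr)+o(1)\Bigr)d^\times\alpha .
\]
On the support of $\Psi$ we have $\mathrm N\alpha=(1+O(\rho))Y_1\cdots Y_r$, so the convolution is $(1+O(\rho))\kappa_Z$. To obtain the lemma, multiply by $c_n/(\kappa_Z\mathrm N\fa)$ and divide by $\sum_{\alpha\equiv\alpha_0}\Psi(\alpha)$, which is asymptotic to $\int\Psi\,d\alpha/(q^{4d}\operatorname{covol}(R))$.
\end{proof}

\subsection{End of the proof of Proposition~\ref{count}}
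Outside a proportion $O(L^{-\kappa/4}+\vartheta/\rho+Y^{-1})$ of the tuples $(n_2,\dots,n_m)$, the following hold for all $j\ne j'$: the integers $n_j\pm n_{j'}$ are safe, $|n_j-n_{j'}|\ge\vartheta H$, and $n_j$ passes through no point of $Z\setminus Z_j$. As $\prod_jw_{n_j}^{Z_j}\le U^3$, the other tuples contribute $o(1)$. So fix a tuple with these properties, and put
\[
q_0=W\prod_{z\in Z}p_z^2,\qquad q_j=q_0\prod_{j'\ne j}|n_{j'}^2-n_j^2| .
\]

The $\OO$-span of $1,x,y,xy$ maps bijectively to each $R_{n_j}$. Choose $\gamma_1,\dots,\gamma_m$ independently in this span, and replace $G$ by
\[
G+q_0\sum_j\gamma_j\prod_{j'\ne j}(x^2+n_{j'}^2).
\]
This preserves the degree bounds and the congruence conditions on $G$, and it translates $G_{(n_j)}$ by $\pm q_j\gamma_j$. We give these translations the distribution of Lemma~\ref{progression}. The normalised coefficients of $G$ then move by $O(\vartheta)$, so the average over $G$ changes by $O(U^3\vartheta/\rho)=o(1)$.

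Now average over the $\gamma_j$ first. Let $\fa_j$ be the product of the points of $Z_j$. If $G_{(n_j)}\fa_j^{-1}$ is prime to $q_j$, then Lemma~\ref{progression} applies. Otherwise the average of $w_{n_j}^{Z_j}$ is zero, unless a marked point dividing $q_j$ also divides $G_{(n_j)}\fa_j^{-1}$. There are $O(1)$ marked points dividing $q_j$, so this happens for a proportion $O(Y^{-1})$ of the $G$. We obtain
\[
\EE_G\prod_jw_{n_j}^{Z_j}(G)=(1+O(\rho))\,\EE_G\prod_j\frac{\delta_{n_j}(W)}{\delta_{n_j}(q_j)}\,1\bigl[G_{(n_j)}\fa_j^{-1}\text{ is prime to }q_j\bigr]+o(1).
\]
Subject to its congruence conditions, $G$ is equidistributed modulo $q_1\cdots q_m$. So the last average is a product of local factors, up to $o(1)$. The factor is $1$ at the primes dividing $W$, since $G\equiv1$ there, and it is $1+O(1/p)$ at the other primes dividing $q_1\cdots q_m$. Hence the product is $\exp(O(\mathfrak s)+o(1))$, where
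\[
\mathfrak s=\sum_{j<j'}\ \sum_{\substack{p\mid n_j^2-n_{j'}^2\\ 1/\rho<p<Y^{1/2}}}\frac1p .
\]

Let $j<j'$ and fix $n_j$. A squarefree $e\le4H^2$ composed of primes in this range divides $n_j^2-n_{j'}^2$ for a proportion $O(2^{\nu(e)}(e^{-1}+Y^{-6}))$ of the $n_{j'}$, where $\nu(e)$ is the number of its prime factors. Expanding the exponential as a sum over such $e$, and using H\"older's inequality, we see that $\exp(C\mathfrak s)$ has average $1+O(\rho)$ for any constant $C$. This proves Proposition~\ref{count}(2), and completes the proof of Theorems~\ref{upper} and~\ref{main}. \qed

\end{document}
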